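\documentclass[11pt]{article}

\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Deformation Quantization of Dirac Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Weyl}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{[[\hbar]]}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\cl}{cl}
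\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\labelenumi}{\textit{\roman{enumi}.)}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We define deformation quantization for arbitrary real or complex Dirac structures in exact Courant algebroids, in terms of bundles of star product algebras with a connection of inner curvature. We prove that every Dirac structure has a quantization, and that the equivalence classes of quantizations are in bijection with the equivalence classes of formal deformations. No regularity is assumed. For a Poisson structure one recovers exactly the star products and Kontsevich's classification. As an application we give a necessary and sufficient condition for a star product on a Poisson manifold and a star product on a coisotropic reduction to be related by a bimodule on the constraint surface. It follows that quantization commutes with reduction when the gauge orbits have vanishing first cohomology.
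\end{abstract}

\tableofcontents

\section{Introduction}

A Dirac structure on a manifold $M$ is a Lagrangian subbundle $L$ of $\TT M=TM\oplus T^*M$ which is involutive for the bracket
\begin{equation}\label{eq:bracket}
[X+\alpha,Y+\beta]=[X,Y]+\mathcal{L}_X\beta-i_Yd\alpha-H(X,Y,\cdot),
\end{equation}
where $H$ is a closed three-form. The notion goes back to Courant's work on constrained systems \cite{courant}; for the twist by $H$ see \cite{severa.weinstein}. Graphs of Poisson tensors and of closed two-forms are Dirac structures, and a constraint surface which is transverse to the leaves of a Poisson manifold inherits one. Further examples are twisted Poisson structures, the Cartan-Dirac structure of a compact Lie group, and generalized complex structures \cite{gualtieri}.

On a Poisson manifold, star products exist and are classified by the formal deformations of the Poisson tensor. This is Kontsevich's theorem \cite{kontsevich}. Keller and Waldmann \cite{keller.waldmann} developed the formal deformation theory of Dirac structures in the hope of finding a notion of quantization for which the same statement holds, and which would be useful in phase space reduction. The difficulty is that there is no evident algebra to deform. Only functions which are constant along $L\cap TM$ have Poisson brackets. The rank of this distribution may jump, and even if it is a foliation there may be no such functions besides the constants.

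Some special cases have been quantized. Tang and Weinstein \cite{tang.weinstein} treated constant Dirac structures on tori. \v{S}evera \cite{severa.dirac} associated stacks of algebroids to formal deformations of \emph{regular} Dirac structures, and asked whether the remaining ones can be quantized as well. From the point of view of derived geometry a Dirac structure is the infinitesimal form of a $1$-shifted symplectic stack, whose quantization is a monoidal category \cite{cptvv,safronov}. This object lies one categorical level above a star product. See also \cite{aitmohamed.mayrand} for curved $A_\infty$-quantizations of regular $1$-shifted coisotropics. The classical deformation theory is by now well understood \cite{gms,singh.zambon}, but to our knowledge it has not been shown to classify quantizations of general Dirac structures.

The first main result of this paper, Theorem~\ref{thm:main}, solves the problem of Keller and Waldmann for exact Courant algebroids. We define quantizations of an arbitrary Dirac structure $L\subset\TT M$, real or complex, and construct a bijection
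\[
\frac{\{\text{quantizations of }L\}}{\text{equivalence}}
\;\cong\;
\frac{\{\text{formal deformations of }L\}}{\text{equivalence}}.
\]
In particular every Dirac structure can be quantized, which gives an answer to \v{S}evera's question. A quantization is a bundle $W$ of star product algebras of formal power series, with a connection $D$ and a $W$-valued two-form $R$ such that
\begin{equation}\label{eq:intro}
D^2=\hbar^{-1}[R,\cdot\,]_\star
\quad\text{and}\quad DR=H.
\end{equation}
The Dirac structure is read off from the constant terms of the commutator, of $D$ and of $R$. One may think of a fibre of $W$ as the observables on an infinitesimal gauge slice, and of $D$ as the rule for changing the slice. We allow canonical pairs of variables to be added to the fibres, and we allow $M$ to be replaced by a submersion over it whose fibres are homologically $2$-connected. For the graph of a Poisson tensor the resulting classes are exactly those of star products, and the bijection is Kontsevich's.

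The second main result, Theorem~\ref{thm:reduction}, is a statement about ordinary star products. Let $C$ be a coisotropic submanifold of a Poisson manifold $P$, transverse to the symplectic leaves and with smooth reduced space $P'$. We prove that star products on $P$ and $P'$ are related by a bimodule deforming a line bundle on $C$ if and only if their Kontsevich classes pull back to equivalent formal Dirac structures on $C$, up to the gauge transformation by the curvature of the bundle. For symplectic $P$ and the trivial bundle this is a theorem of Bordemann \cite{bordemann}. For $C=P$ it is the description of Morita equivalence by Bursztyn, Dolgushev and Waldmann \cite{bdw}. The compatibility of quantization with reduction is known for symplectic manifolds \cite{bordemann,reichert} and for homogeneous star products \cite{des}, and is stated as an open question for Poisson manifolds in \cite{enst}. Corollary~\ref{cor:QR} establishes it whenever the gauge orbits have vanishing first cohomology, for instance for compact semisimple groups.

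Our tools are Fedosov's recursion \cite{fedosov} and Kontsevich's local formality morphism. The classical version of \eqref{eq:intro} is familiar from coupling Poisson and Dirac structures \cite{vorobjev,brahic.fernandes}. The quantum version, and the idea of solving it by applying the formality morphism to a family, are taken from \cite{cft,kontsevich.varieties,severa.families,severa.dirac}; see also \cite{correa.noja} for the lifting problem with a prescribed product. The new ingredient is that \emph{every} Dirac structure comes from a family of formal Poisson discs, in an essentially unique way. The reason is that Fedosov's recursion for such a family meets a single obstruction, and this obstruction is the Courant tensor of $L$. We do not treat non-exact Courant algebroids or $^*$-involutions.

The plan is as follows. Section~\ref{sec:dirac} collects facts about formal Dirac structures and proves a descent property. In Section~\ref{sec:models} we construct the families of Poisson discs. Section~\ref{sec:quant} contains the definition of quantization, the classification and examples. Section~\ref{sec:reduction} deals with reduction. The properties of the formality morphism which we need are established in Appendix~\ref{sec:formality}.

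\smallskip\noindent
\textbf{Conventions:} Manifolds are real and connected. Functions, tensors and vector bundles are complex, so that $TM$ denotes the complexified tangent bundle. Star products are bidifferential and unital, with $f\star g-g\star f=\hbar\{f,g\}+O(\hbar^2)$. Repeated indices are summed.

\section{Preliminaries on Formal Dirac Structures}
\label{sec:dirac}

This section fixes the classical side of the correspondence. For background we refer to \cite{courant,keller.waldmann}.

\subsection{Formal Deformations and Their Equivalence}

We equip $\TT M$ with the bracket \eqref{eq:bracket} and the pairing $\scal{X+\alpha,Y+\beta}=\alpha(Y)+\beta(X)$. The operators $\ad e=[e,\cdot\,]$ are derivations of both, and
\[
[e,e']+[e',e]=d\scal{e,e'},\qquad \ad(df)=0.
\]
A Lagrangian subbundle $L$ has the Courant tensor $T_L(e_1,e_2,e_3)=\scal{[e_1,e_2],e_3}$, and $L$ is Dirac if and only if $T_L=0$. In this case $L$ is a Lie algebroid, with complex $(\Omega^\bullet(L),d_L)$ and cohomology $H^\bullet(L)$. For a two-form $B$ we put $e^B(X+\alpha)=X+\alpha+i_XB$. Then $e^BL$ is a Dirac structure for the three-form $H+dB$.

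Let $L$ be a Dirac structure. A \emph{formal Lagrangian} deforming $L$ is a submodule $\Lambda\subset\Gamma(\TT M)\hh$ which, after the choice of a Lagrangian complement to $L$, is the graph of some $\omega\in\hbar\Omega^2(L)\hh$. For $n\geq1$ let
\[
\cG_n=\{\exp(\hbar^n\ad e)\;:\;e\in\Gamma(\TT M)\hh\}.
\]
These are groups by the Baker-Campbell-Hausdorff formula.

\begin{definition}
A formal deformation of $L$ is a formal Lagrangian $\Lambda$ deforming $L$ with $T_\Lambda=0$. Two formal deformations are equivalent if they lie in the same $\cG_1$-orbit. The set of equivalence classes is denoted by $\Def(L)$.
\end{definition}

\begin{remark}
The condition $T_\Lambda=0$ is the cubic equation of \cite{keller.waldmann}. Our equivalence is the gauge equivalence of the corresponding $L_\infty$-algebra, see \cite{singh.zambon}. For $H=0$ it is generated by formal diffeomorphisms and by $e^B$ with $B=O(\hbar)$ exact, whereas \cite{keller.waldmann} uses the diffeomorphisms only. For Poisson structures the two relations agree, as we show in the proof of Corollary~\ref{cor:poisson}.
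\end{remark}

If two formal Lagrangians $\Lambda'$ and $\Lambda$ agree modulo $\hbar^n$, their \emph{difference} at order $n$ is the form $c\in\Omega^2(L)$ with
\[
\scal{l',l}=\hbar^nc(l'_0,l_0)+O(\hbar^{n+1})
\qquad\text{for } l'\in\Lambda',\ l\in\Lambda.
\]
Here the subscript $0$ denotes reduction modulo $\hbar$. In terms of graphs, $c$ is the coefficient of $\hbar^n$ in $\omega'-\omega$.

\begin{lemma}\label{lem:linear}
Let $\Lambda'\equiv\Lambda$ modulo $\hbar^n$, with difference $c$.
\begin{enumerate}
\item If $T_\Lambda=O(\hbar^n)$, then $T_{\Lambda'}=T_\Lambda+\hbar^nd_Lc+O(\hbar^{n+1})$.
\item If $\Lambda'=\exp(\hbar^n\ad e)\Lambda$, then $c=-d_L\lambda$ with $\lambda=\scal{e_0,\cdot}|_L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part holds because the term of the Courant tensor of a graph which is linear in $\omega$ is $d_L\omega$, see \cite[Sect.~4.3]{keller.waldmann}. For the second part let $l,m\in\Gamma(L)$ have vector parts $X,Y$. Then
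\[
c(l,m)=\scal{[e_0,l],m}=-X\lambda(m)+Y\lambda(l)+\lambda([l,m]).\qedhere
\]
\end{proof}

\subsection{Pull-Backs and Descent}

A map $f:N\to M$ is \emph{transverse} to $L$ if the image of $Tf$ and the projection of $L$ to $TM$ span $TM$ at all points of $f(N)$. In this case
\[
f^!L=\{X+f^*\alpha\;:\;Tf(X)+\alpha\in L\}
\]
is a Dirac structure for $f^*H$, and formal deformations pull back in the same way. Sections $X+f^*\alpha$ and $Y+\alpha$ are called \emph{related} if $X$ and $Y$ are $f$-related. Brackets of related sections are related. If $q$ is a submersion, then $q^!\Lambda$ is generated by sections related to elements of $\Lambda$. Hence $T_{q^!\Lambda}=q^*T_\Lambda$, and
\begin{equation}\label{eq:related}
\exp(\hbar^n\ad\tilde e)\,q^!\Lambda=q^!\exp(\hbar^n\ad e)\Lambda
\end{equation}
whenever $\tilde e$ is related to $e$.

We write $\pr:M\times\R\to M$ for the projection and $j_t$ for the inclusion of $M\times\{t\}$. We also fix a smooth function $\chi(t)$ which is $0$ for $t\leq\frac13$ and $1$ for $t\geq\frac23$.

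\begin{lemma}\label{lem:concordance}
Two formal deformations $\Lambda_0,\Lambda_1$ of $L$ are equivalent if and only if there is a formal deformation $\Lambda$ of $\pr^!L$ with $j_0^!\Lambda=\Lambda_0$ and $j_1^!\Lambda=\Lambda_1$. One can then choose $\Lambda$ equal to $\pr^!\Lambda_0$ for $t<\frac13$ and to $\pr^!\Lambda_1$ for $t>\frac23$.
\end{lemma}
\begin{proof}
Let $\Gamma'$ be the space of formal sections of $\TT(M\times\R)$ without $\partial_t$-component. Dropping the $dt$-component turns them into $t$-dependent sections of $\TT M$. This is compatible with brackets, and it maps $\Lambda\cap\Gamma'$ onto the $t$-dependent sections of $j_t^!\Lambda$. So if $\Lambda_1=\exp(\hbar\ad e)\Lambda_0$, we can take $\Lambda=\exp(\hbar\ad(\chi e))\pr^!\Lambda_0$.

Conversely, since $\partial_t\in\pr^!L$, the module $\Lambda$ contains a section $\partial_t+\hbar e$ with $e\in\Gamma'$. The bracket with it preserves $\Lambda\cap\Gamma'$ and acts on $t$-dependent sections as $\partial_t+\hbar\ad e_t$. Thus $j_t^!\Lambda=g_t\Lambda_0$, where $\partial_tg_t=-\hbar\ad(e_t)g_t$ and $g_0=\id$. By the Magnus expansion $g_t\in\cG_1$.
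\end{proof}

Applying the lemma together with $(f\times\id)^!$, we see that a transverse map induces a map $f^!:\Def(L)\to\Def(f^!L)$.

\begin{definition}
A cover of $M$ is a surjective submersion $q:Q\to M$ whose fibres are connected and have no de Rham cohomology in degrees one and two.
\end{definition}

We use the following result of Crainic \cite[Thm.~2]{crainic}. If the fibres of a surjective submersion $q$ are connected and have no cohomology in degrees $1,\ldots,m$, then
\begin{equation}\label{eq:crainic}
q^*:H^j(L)\to H^j(q^!L)\quad\text{is bijective for $j\leq m$ and injective for $j=m+1$.}
\end{equation}
The reference deals with real Lie algebroids. For the zero algebroid it says that the fibrewise de Rham complex, with coefficients in a pulled back bundle, is exact in degrees $1,\ldots,m$. The complex case follows from this by the spectral sequence of the subalgebroid $\ker Tq\subset q^!L$. Applied to tangent bundles of fibres, \eqref{eq:crainic} shows that a composition of covers is a cover. Pull-backs of covers are covers, and hence so are fibre products.

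\begin{proposition}\label{prop:descent}
For a cover $q:Q\to M$ the map $q^!:\Def(L)\to\Def(q^!L)$ is bijective. It is injective for every surjective submersion whose fibres are connected and have vanishing first cohomology.
\end{proposition}
\begin{proof}
Suppose $q^!\Lambda'=g\,q^!\Lambda$ with $g=\exp(\hbar^n\ad e)$. Then $\Lambda'\equiv\Lambda$ modulo $\hbar^n$, and their difference $c$ satisfies $q^*c=-d\lambda$, where $\lambda=\scal{e_0,\cdot}\in\Omega^1(q^!L)$. By \eqref{eq:crainic} with $m=1$ we can write $\lambda=q^*\mu+df$. Choose $a\in\Gamma(\TT M)$ with $\scal{a,\cdot}|_L=\mu$ and a related section $\tilde a$. Then $e_0-\tilde a-df$ is a section of $q^!L$, and we extend it to an element $l\in q^!\Lambda$. We obtain
\[
g=g'\exp(\hbar^n\ad\tilde a)\exp(\hbar^n\ad l)\qquad\text{with } g'\in\cG_{n+1}.
\]
The last factor preserves $q^!\Lambda$. By \eqref{eq:related} we get $q^!\Lambda'=g'q^!\exp(\hbar^n\ad a)\Lambda$. Iterating, we find $h\in\cG_1$ on $M$ with $q^!\Lambda'=q^!h\Lambda$, that is $\Lambda'=h\Lambda$.

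For surjectivity let $\Theta$ be a formal deformation of $q^!L$. Suppose $\Theta\equiv q^!\Lambda$ modulo $\hbar^n$ for a formal Lagrangian $\Lambda$ on $M$, with difference $c$. Then $T_\Lambda=\hbar^no+O(\hbar^{n+1})$ with $q^*o+dc=0$, by Lemma~\ref{lem:linear}. In particular $o$ is closed. Now \eqref{eq:crainic} with $m=2$ gives $c=q^*b+d\lambda$. Change $\Lambda$ by $\hbar^nb$, and replace $\Theta$ by $\exp(\hbar^n\ad e)\Theta$ where $\scal{e,\cdot}$ restricts to $\lambda$. The congruence then holds modulo $\hbar^{n+1}$. In the limit $q^!\Lambda$ is equivalent to $\Theta$, and therefore $T_\Lambda=0$.
\end{proof}

\section{Poisson Models for Dirac Structures}
\label{sec:models}

We now describe a Dirac structure on a manifold $Q$ by a family of formal Poisson discs parametrized by $Q$. We begin with the constant terms of such a family, which are a matter of linear algebra.

\subsection{Symbols}

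For a vector bundle $V\to Q$ we put $U=TQ\oplus V^*$.

\begin{definition}
A symbol on $V$ is a skew-symmetric form $s\in\Gamma(\Wedge^2U^*)$ such that $\eta\mapsto s(\eta,\cdot)$ is an injective bundle map $V^*\to U^*$.
\end{definition}

Let $K\subset U$ be the $s$-orthogonal of $V^*$. For $u\in K$ the form $s(u,\cdot)$ lies in $T^*Q$, and we define
\begin{equation}\label{eq:Ls}
L_s=\{X+s(u,\cdot)\;:\;u=X+\eta\in K\}\subset\TT Q.
\end{equation}
We say that $s$ \emph{presents} $L_s$. The same definitions apply to formal series in $\hbar$ whose constant term is a symbol.

\begin{lemma}\label{lem:symbol}
Let $s$ be a symbol.
\begin{enumerate}
\item $L_s$ is Lagrangian, and \eqref{eq:Ls} identifies $K$ with $L_s$ and $K\cap V^*$ with $L_s\cap T^*Q$.
\item If $f$ is transverse to $L_s$, then $f^*s$ is a symbol on $f^*V$ which presents $f^!L_s$.
\item If $s'=s+\hbar^nb$ are formal symbols, $n\geq1$, then the difference of $L_{s'}$ and $L_s$ at order $n$ is $b|_K$ modulo $\hbar$. Likewise, the derivative of $s\mapsto L_s$ is $b\mapsto b|_K$. So at each point of $Q$ this map is a submersion to the Lagrangian Grassmannian.
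\end{enumerate}
\end{lemma}
\begin{proof}
The form $s$ pairs $V^*$ perfectly with $U/K$, so $K$ has rank $\dim Q$. If $u\in K$ is mapped to zero, then $u\in V^*$ and $s(u,\cdot)=0$, whence $u=0$. Given a second symbol $s'$ on $V$, the images of $u'\in K'$ and $u\in K$ have pairing
\[
s'(u',u)+s(u,u')=(s'-s)(u',u).
\]
This proves \textit{i.)} and \textit{iii.)}. If $(f^*s)(\eta,\cdot)=0$, then $s(\eta,\cdot)$ lies in $L_s\cap T^*Q$ and annihilates the image of $Tf$. By transversality it is zero, so $\eta=0$. The formula for $L_{f^*s}$ is immediate from \eqref{eq:Ls}.
\end{proof}

Since $K\cap V^*$ is the radical of $s|_{V^*}$, the rank of $V$ has the same parity as $\dim(L_s\cap T^*Q)$. The \emph{stabilization} of $s$ is its orthogonal sum with the standard symplectic plane. It is a symbol on $V\oplus\CC^2$ presenting the same $L_s$.

\subsection{Comparison and Existence of Symbols}

An \emph{isomorphism} of symbols is a linear isomorphism $\varphi:U\to U'$ which commutes with the projections to $TQ$ and satisfies $\varphi^*s'=s$. Isomorphic symbols present the same Lagrangian $L$, and $\varphi$ restricts to the canonical identification $K\cong L\cong K'$.

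\begin{lemma}\label{lem:compare}
Let $s$ and $s'$ present the same $L$ on bundles of the same rank. Then the pointwise isomorphisms from $s$ to $s'$ form a cover $Z\to Q$. At each point the group $\Aut(s)$ is $2$-connected and acts on $V^*$ with determinant one.
\end{lemma}
\begin{proof}
Consider the linear maps $\varphi:U\to U'$ which commute with the projections to $TQ$ and are canonical on $K$. They form an affine bundle modelled on $\Hom(U/K,V'^*)$. For such $\varphi$, the defect $\varphi^*s'-s$ vanishes as soon as one argument lies in $K$, so it belongs to $\Wedge^2(U/K)^*$. If the defect is zero, then $\varphi$ is injective on $V^*$ and hence bijective. Thus $Z$ is the zero set of the defect. At a bijective $\varphi$ the fibrewise derivative of the defect is
\begin{equation}\label{eq:derivative}
\psi\longmapsto\big((u,v)\mapsto s'(\psi u,\varphi v)-s'(\psi v,\varphi u)\big).
\end{equation}
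It is surjective, because $s'$ pairs $V'^*$ perfectly with $U'/K'$. Hence $Z$ is a manifold and $Z\to Q$ is a submersion.

Now fix a point of $Q$ and a complement $\Sigma$ of $K\cap V^*$ in $V^*$. Then $\Sigma$ is symplectic and $U=\Sigma\oplus\Sigma^\perp$. The restriction of $s$ to $\Sigma^\perp$ is a symbol presenting $L$, with $K\cap V^*$ in the role of $V^*$. The same holds for $s'$, and $\dim\Sigma=\dim\Sigma'$. To see that the fibre of $Z$ is non-empty we may therefore assume $\Sigma=\Sigma'=0$. Then $V^*\subset K$, so every $\varphi$ is bijective, and $s'$ vanishes on $V'^*\times V'^*$. The defect is then an affine function of $\varphi$ with surjective linear part \eqref{eq:derivative}, and so it has a zero.

The fibre of $Z$ is thus a torsor over the algebraic group $\Aut(s)$. This group acts trivially on $K\cap V^*$ and on $U/V^*$, and it maps onto the symplectic group of $V^*/(K\cap V^*)\cong\Sigma$. This gives the claim about the determinant. It also shows that the kernel is unipotent, hence contractible. As $\mathrm{Sp}(\Sigma)$ is $2$-connected, so is $\Aut(s)$.
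\end{proof}

\begin{lemma}\label{lem:exist}
For every Lagrangian subbundle $L\subset\TT M$ there is a cover $q:Q\to M$ with a symbol presenting $q^!L$.
\end{lemma}
\begin{proof}
At a point $x$ we can write $L_x=\{X+i_X\omega+\eta: X\in T,\ \eta\in T^\circ\}$, with a subspace $T\subset T_xM$, its annihilator $T^\circ$, and a two-form $\omega$. It is presented by
\[
s(X+\eta,Y+\eta')=\omega(X,Y)+\eta(Y)-\eta'(X),\qquad V^*=T^\circ.
\]
By stabilization, $L_x$ has symbols of every rank $k>\dim M$ of the right parity.

For a bundle $V\to M$ let $\cP(V)$ be the set of all symbols on some $V_x$ which present $L_x$. By Lemma~\ref{lem:symbol}, \textit{iii.)}, the projection $\cP(V)\to M$ is a submersion. Its image is open, so the parity does not depend on $x$. We fix $k>\dim M$ of this parity. Then $L$ is locally presented by symbols on trivial bundles of rank $k$. By Lemma~\ref{lem:compare} these are locally isomorphic on overlaps, and the determinant of an isomorphism does not depend on its choice. The determinants therefore form a smooth cocycle and define a line bundle $\ell\to M$. Every symbol of rank $k$ presenting $L_x$ comes with an isomorphism $\det V_x\cong\ell_x$. This isomorphism depends smoothly on the symbol, since the proof of Lemma~\ref{lem:compare} applies with parameters.

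Take $V=\ell\oplus\CC^{k-1}$. Then $\det V=\ell$, and the isomorphism just described is a smooth function $\Delta:\cP(V)\to\CC^\times$. The group $\mathrm{GL}(V_x^*)\ltimes\Hom(T_xM,V_x^*)$ acts transitively on $\cP(V)_x$, and it rescales $\Delta$ by the determinant or its inverse. Hence $Q=\Delta^{-1}(1)\to M$ is a surjective submersion with fibres
\[
\big(\mathrm{SL}(V_x^*)\ltimes\Hom(T_xM,V_x^*)\big)\big/\Aut(s).
\]
Both groups are $2$-connected, and so is the quotient. The tautological form on $q^*(TM\oplus V^*)$, pulled back by $Tq$, is a symbol presenting $q^!L$.
\end{proof}

\subsection{The Fedosov Recursion}

Let $\cO_V=\prod_{k\geq0}S^kV^*$ be the bundle of formal power series in linear fibre coordinates $y^i$ on $V$, and let $\mm$ be the ideal generated by the $y^i$. A \emph{triple} $(\pi,D,R)$ on $V$ consists of a fibrewise bivector field $\pi$, defining a bracket $\{\cdot,\cdot\}$ on $\cO_V$, a connection $D$ on $\cO_V$ acting by derivations of the product, and a form $R\in\Omega^2(Q,\cO_V)$. In a local trivialization of $V$ we have $D=d+A$, where $A$ is a one-form with values in formal vector fields. The triple is then encoded by the $\cO_V$-valued form on $U$
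\begin{equation}\label{eq:sigma}
\sigma(X+\eta,Y+\eta')=R(X,Y)+A_X\eta'-A_Y\eta+\{\eta,\eta'\}.
\end{equation}
We denote the triple by $\sigma$ as well. A change of trivialization adds a linear vector field to $A$. So $s=\sigma|_{y=0}$ is globally defined, and the triples form an affine space over $\cA^2$, where $\cA^j=\Gamma(\cO_V\otimes\Wedge^jU^*)$.

\begin{definition}
A Poisson model is a triple such that $s$ is a symbol, $\pi$ is Poisson, $D$ acts by derivations of the bracket, and
\begin{equation}\label{eq:model}
D^2=\{R,\cdot\,\},\qquad DR=H.
\end{equation}
It presents $L_\sigma=L_s$. Formal triples and formal Poisson models are defined in the same way on $\cO_V\hh$, with the undeformed product.
\end{definition}

Let $e^I$ be the local frame of $U^*$ dual to the frame $\partial_a,y^i$ of $U$, and write $\sigma=\frac12\sigma_{IJ}e^I\wedge e^J$. We put
\begin{equation}\label{eq:Phi}
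\Phi(\sigma)=\Big(d+\sigma_{Ij}\,e^I\wedge\frac{\partial}{\partial y^j}\Big)\sigma-H
=d\sigma+\tfrac12[\sigma,\sigma]-H,
\end{equation}
where the bracket is the fibrewise Schouten bracket. With $v_a=D_{\partial_a}$ and $v_i=\{y^i,\cdot\}$ the components are $\Phi_{IJK}=v_I\sigma_{JK}+v_J\sigma_{KI}+v_K\sigma_{IJ}-H_{IJK}$. Sorted by their form degree on $Q$, they are the Jacobiator $\Phi^0$, the failure $\Phi^1$ of $D$ to preserve the bracket, $\Phi^2=D^2-\{R,\cdot\}$, and $\Phi^3=DR-H$. Hence $\Phi(\sigma)\in\cA^3$ is globally defined, and the equations of a Poisson model read $\Phi(\sigma)=0$. Every triple satisfies the Bianchi identity
\begin{equation}\label{eq:bianchi}
d\Phi+[\sigma,\Phi]=0.
\end{equation}

Suppose $s$ is a symbol. The operator $\delta=[s,\cdot\,]=s_{Ij}e^I\wedge\partial/\partial y^j$ is the Koszul differential of the embedding $V^*\to U^*$, whose image is the annihilator of $K$. After the choice of a complement to this image it has the usual homotopy $h$, which is $C^\infty(Q)$-linear and raises the degree in $y$ by one. Thus
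\begin{equation}\label{eq:koszul}
a=\delta ha\qquad\text{whenever $\delta a=0$ and $a|_{y=0}$ vanishes on $K$.}
\end{equation}
The same holds for formal symbols, with $h$ linear over $C^\infty(Q)\hh$. The next lemma identifies the only obstruction which \eqref{eq:koszul} leaves.

\begin{lemma}\label{lem:courant}
If $\sigma$ is a (formal) triple for which $s$ is a symbol, then the restriction of $\Phi(\sigma)|_{y=0}$ to $K\cong L_s$ is the Courant tensor of $L_s$. In particular, a (formal) Poisson model presents a (formal) Dirac structure.
\end{lemma}
\begin{proof}
Locally $\Phi|_{y=0}=ds+\delta\sigma_1-H$, where $\sigma_1$ is the part of $\sigma$ linear in $y$. The middle term vanishes on $K$. Here $d$ is the differential of the bracket $[X+\eta,Y+\eta']=[X,Y]+X(\eta')-Y(\eta)$ on $U$. Let $u_i=X_i+\eta_i$ be sections of $K$, and put $\alpha_i=s(u_i,\cdot)$, so that $\alpha_i(X_j)=s(u_i,u_j)$. The Courant tensor on the sections $X_i+\alpha_i$ is $-H(X_1,X_2,X_3)$ plus
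\begin{align*}
&\alpha_3([X_1,X_2])+(\mathcal{L}_{X_1}\alpha_2)(X_3)-d\alpha_1(X_2,X_3)\\
&\quad=X_1s(u_2,u_3)-X_2s(u_1,u_3)+X_3s(u_1,u_2)\\
&\qquad-s([u_1,u_2],u_3)+s([u_1,u_3],u_2)-s([u_2,u_3],u_1).
\end{align*}
The right hand side is $ds(u_1,u_2,u_3)$.
\end{proof}

\begin{theorem}\label{thm:fedosov}
Let $\Lambda$ be a formal deformation of a Dirac structure $L$ on $Q$. Let $\sigma$ be a formal triple such that $s$ modulo $\hbar$ is a symbol presenting $L$. Then there is a formal Poisson model $\tilde\sigma$ which presents $\Lambda$ and has the same symbol as $\sigma$ modulo $\hbar$. Moreover:
\begin{enumerate}
\item $\tilde\sigma=\sigma$ on every open set on which $\sigma$ is already a model presenting $\Lambda$.
\item $\tilde\sigma\equiv\sigma$ modulo $\hbar$ if the reduction of $\sigma$ modulo $\hbar$ is a Poisson model.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a bundle map which extends two-forms on $K\cong L$ to two-forms on $U$. If $L_s\equiv\Lambda$ modulo $\hbar^n$, with difference $c$, we subtract $\hbar^n$ times the extension of $c$ from $\sigma$. By Lemma~\ref{lem:symbol} the congruence improves by one order. In the limit $L_s=\Lambda$.

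Now suppose that $\Phi(\sigma)$ has no terms of degree less than $k$ in $y$, and let $\Phi_k$ be its term of degree $k$. For $k=0$ it vanishes on $K$ by Lemma~\ref{lem:courant}. For $k\geq1$ the terms of degree $k-1$ in \eqref{eq:bianchi} give $\delta\Phi_k=0$. In both cases $\Phi_k=\delta h\Phi_k$. Replacing $\sigma$ by $\sigma-h\Phi_k$ does not affect $s$, and it changes $\Phi$ by $-\Phi_k$ plus terms of degree at least $k+1$. The process converges to a model $\tilde\sigma$. All corrections are $C^\infty(Q)\hh$-linear in the errors which they remove. This gives \textit{i.)} and \textit{ii.)}.
\end{proof}

\section{Existence and Classification of Quantizations}
\label{sec:quant}

In this section we replace the Poisson discs by star product algebras and prove the first main theorem.

\subsection{Definition of Quantizations}

By a \emph{fibrewise operator} we mean a series in $\hbar$ of (poly)differential operators in the variables $y$, with coefficients in $\Gamma(\cO_V)$. Each term is required to have finite order locally on $Q$.

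\begin{definition}
A quantum model $\cW=(\star,D,R)$ on $V\to Q$ consists of a fibrewise star product on $W=\cO_V\hh$, a connection $D$ on $W$ acting by derivations of $\star$, and a form $R\in\Omega^2(Q,W)$. Locally $D-d$ must take values in fibrewise operators. We require that \eqref{eq:model} holds for the bracket
\[
\{a,b\}=\hbar^{-1}(a\star b-b\star a),
\]
and that the reduction modulo $\hbar$ is a Poisson model.
\end{definition}

This Poisson model is the \emph{classical limit} of $\cW$. The symbol of $\cW$ and the Dirac structure presented by $\cW$ are those of its classical limit. There are four basic operations, which apply equally to Poisson models.
\begin{enumerate}
\item \emph{Transport} by a map $S\circ\phi$. Here $\phi:\cO_V\to\cO_{V'}$ is a formal change of fibre coordinates, and $S=\id+O(\hbar)$ is a fibrewise operator with $S1=1$.
\item The \emph{shift} by a form $r\in\Omega^1(Q,W)$ which vanishes at $y=\hbar=0$:
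\begin{equation}\label{eq:shift}
D\longmapsto D+\{r,\cdot\,\},\qquad R\longmapsto R+Dr+\tfrac12\{r,r\},
\end{equation}
where $\frac12\{r,r\}(X,Y)=\{r(X),r(Y)\}$.
\item \emph{Stabilization} $\cW\otimes\Weyl$. Here $\Weyl=\CC[[z,\zeta,\hbar]]$ carries the Moyal product with $\{\zeta,z\}=1$ and the trivial connection, the tensor product is completed, and $R$ is unchanged.
\item \emph{Pull-back} along a map which is transverse to the presented Dirac structure.
\end{enumerate}
An \emph{isomorphism} is a transport followed by a shift. We call it \emph{small} if $\phi=\id$ and $r=O(\hbar)$. A transport changes the symbol by the linear part of $\phi$. A shift pulls the symbol back by $X+\eta\mapsto X+r_1(X)+\eta$, where $r_1$ is the linear part of $r$ modulo $\hbar$. So isomorphisms of models induce isomorphisms of symbols, and every isomorphism of symbols can be realized in this way. In particular, the first three operations preserve the presented Dirac structure.

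\begin{definition}\label{def:quantization}
A quantization of a Dirac structure $L$ on $M$ is a cover $q:Q\to M$ with a quantum model on $Q$, for the three-form $q^*H$, which presents $q^!L$. Two quantizations $(Q_0,\cW_0)$ and $(Q_1,\cW_1)$ are equivalent if there is a cover $Q\to M$ with maps $f_i:Q\to Q_i$ over $M$ such that $f_0^*\cW_0$ and $f_1^*\cW_1$ become isomorphic after finitely many stabilizations of each.
\end{definition}

The maps $f_i$ are automatically transverse, because $q_i^!L$ contains $\ker Tq_i$. That this relation is transitive will follow from Theorem~\ref{thm:main}.

\subsection{A Moser Argument}

Two quantum models on $Q$ presenting $L$ are called \emph{concordant} if they are the restrictions to $t=0$ and $t=1$ of a quantum model on $Q\times\R$, for $\pr^*H$, which presents $\pr^!L$.

\begin{lemma}\label{lem:moser}
Two quantum models are isomorphic if and only if they are concordant. If the classical limit of the concordance is pulled back from $Q$, the isomorphism can be chosen small.
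\end{lemma}
\begin{proof}
Given an isomorphism $(\phi,S,r)$, identify the two vector bundles by the linear part of $\phi$. The coordinate changes $y\mapsto t^{-1}\phi(ty)$, the operators $\id+t(S-\id)$ and the form $tr$ define an isomorphism over $Q\times\R$. Applied to the pull-back of the first model, it produces a concordance.

Conversely, let a concordance with symbol $s$ be given. Since $\partial_t\in\pr^!L$, there is a section $\eta$ of $V^*$ with $s(\partial_t+\eta,\cdot)=0$. We shift by $\eta\,dt$, which does not affect the restrictions to the slices, and obtain $s(\partial_t,\cdot)=0$. This means that $i_{\partial_t}R$ vanishes at $y=\hbar=0$, and that $D_{\partial_t}$ preserves $\mm$ modulo $\hbar$.

It follows that $D_{\partial_t}$ has a parallel transport of the form $S\circ\phi$. Indeed, modulo $\hbar$ one solves linear differential equations on the finite rank bundles $\cO_V/\mm^k$, and the higher orders are given by iterated integrals. We trivialize $W$ along $\R$ by this transport. Then $\star$ is independent of $t$, and
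\[
D=dt\,\partial_t+D_t,\qquad R=R_t+dt\wedge\rho_t,
\]
where $\rho_t$ vanishes at $y=\hbar=0$. The $dt$-components of \eqref{eq:model} are
\[
\partial_tD_t=\{\rho_t,\cdot\,\},\qquad\partial_tR_t=D_t\rho_t.
\]
The shift of $(D_0,R_0)$ by $r_t=\int_0^t\rho_\tau\,d\tau$ solves the same equations with the same initial values. So it equals $(D_t,R_t)$. If the classical limit is a pull-back, then $\eta=0$, $\phi=\id$ and $\rho_t=O(\hbar)$.
\end{proof}

\subsection{The Characteristic Class}

Kontsevich's formality morphism turns a formal Poisson model $\sigma$ into a quantum model $\cK(\sigma)$ with the same classical limit. Conversely, a quantum model $\cW$ determines a formal Poisson model $\sigma(\cW)$. We have $\sigma(\cK(\sigma))=\sigma$, and $\cK(\sigma(\cW))$ is related to $\cW$ by a small isomorphism. Both constructions commute with pull-backs. All this is proved in Propositions~\ref{prop:K} and~\ref{prop:deq}.

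\begin{definition}
The characteristic class of a quantum model $\cW$ presenting $L$ is
\[
\cl(\cW)=[L_{\sigma(\cW)}]\in\Def(L).
\]
\end{definition}

For a scalar form $B\in\Omega^2(Q)\hh$ we denote by $\cW+B$ the model $(\star,D,R+B)$.

\begin{proposition}\label{prop:class}
Let $L$ be a Dirac structure on $Q$.
\begin{enumerate}
\item The class is invariant under isomorphisms and stabilization. It satisfies $\cl(f^*\cW)=f^!\cl(\cW)$, and $\cl(\cW+B)=e^B\cl(\cW)$ for closed $B$.
\item If $L$ is presented by a symbol, then every element of $\Def(L)$ is the class of a quantum model with this symbol. If $L$ is presented by a Poisson model, then the quantum model can be chosen with this classical limit.
\item Two quantum models with the same symbol and the same class are isomorphic. If they also have the same classical limit, the isomorphism can be chosen small.
\end{enumerate}
\end{proposition}
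\begin{proof}
Isomorphic models are the ends of a concordance $\widetilde\cW$ by Lemma~\ref{lem:moser}. Applying Lemma~\ref{lem:concordance} to $L_{\sigma(\widetilde\cW)}$ shows that their classes agree. For the rest of \textit{i.)} we may thus assume $\cW=\cK(\sigma)$. By Proposition~\ref{prop:K} the three operations commute with $\cK$, and their effect on $L_\sigma$ is as claimed by \eqref{eq:Ls} and Lemma~\ref{lem:symbol}.

For \textit{ii.)} we apply Theorem~\ref{thm:fedosov} to any triple with the given symbol, or to the given Poisson model, and then apply $\cK$.

For \textit{iii.)} we may assume that the models are $\cK(\sigma_0)$ and $\cK(\sigma_1)$. Let $\Lambda$ be a formal deformation of $\pr^!L$ which joins $L_{\sigma_0}$ to $L_{\sigma_1}$ as in the last part of Lemma~\ref{lem:concordance}. Consider the formal triple
\[
\sigma=(1-\chi)\pr^*\sigma_0+\chi\pr^*\sigma_1
\]
on $Q\times\R$. Modulo $\hbar$ its symbol is the pull-back of the common symbol, so it presents $\pr^!L$. For $t<\frac13$ and for $t>\frac23$ the triple is a model presenting $\Lambda$. Theorem~\ref{thm:fedosov} corrects it to a model $\tilde\sigma$ without changing it on these sets. Then $\cK(\tilde\sigma)$ is a concordance, and Lemma~\ref{lem:moser} gives an isomorphism. If $\sigma_0\equiv\sigma_1$ modulo $\hbar$, then $\tilde\sigma\equiv\pr^*\sigma_0$ modulo $\hbar$, and the isomorphism is small.
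\end{proof}

\subsection{The Classification Theorem}

For a quantization $(Q,\cW)$ of a Dirac structure $L$ on $M$, Proposition~\ref{prop:descent} provides a unique element of $\Def(L)$ whose pull-back to $Q$ is $\cl(\cW)$. We call it the characteristic class of the quantization.

\begin{theorem}\label{thm:main}
Let $H$ be a closed three-form on $M$ and let $L\subset\TT M$ be any Dirac structure. Then $L$ has a quantization. Two quantizations are equivalent if and only if their characteristic classes agree, and the characteristic class is a bijection
\[
\{\text{quantizations of }L\}\big/\text{equivalence}\;\longrightarrow\;\Def(L).
\]
\end{theorem}
\begin{proof}
Equivalent quantizations have the same class by Proposition~\ref{prop:class}, \textit{i.)}, and Proposition~\ref{prop:descent}.

Let $\Lambda$ be a formal deformation of $L$, for instance the trivial one. By Lemma~\ref{lem:exist} there is a cover $q$ with a symbol presenting $q^!L$. By Proposition~\ref{prop:class}, \textit{ii.)}, there is a quantum model of class $[q^!\Lambda]$. This proves existence and surjectivity.

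Finally, let two quantizations have the same class. We pull both back to the fibre product $Q$ of their covers. Their ranks have the same parity, so they become equal after stabilization. We pull back once more, to the cover $Z\to Q$ of Lemma~\ref{lem:compare}. Over $Z$ there is a tautological isomorphism between the two symbols. We realize it by a linear transport and a shift of one of the models. The two models now have the same symbol and the same class. By Proposition~\ref{prop:class}, \textit{iii.)}, they are isomorphic.
\end{proof}

\subsection{Examples: Poisson, Presymplectic and Other Structures}

Let $(M,\pi)$ be a Poisson manifold and $H=0$. We identify the bundle $J_M$ of infinite jets of functions with $\cO_{TM}$, using the exponential map of a torsion-free connection. It carries the flat Grothendieck connection $D$, whose flat sections are the jets of functions. Together with the Poisson bracket of jets and $R=0$, this is a Poisson model $J(\pi)$ with symbol
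\[
s(X+\eta,Y+\eta')=\eta(Y)-\eta'(X)+\pi(\eta,\eta').
\]
It presents $\gr\pi=\{\pi(\eta,\cdot)+\eta\}$. In the same way, a formal Poisson structure $\pi_\hbar=\pi+\hbar\pi_1+\cdots$ gives a formal model $J(\pi_\hbar)$ presenting $\gr\pi_\hbar$. A star product $\star$ for $\pi$ gives a quantum model $J(\star)$.

We recall the global form of Kontsevich's classification from \cite{dolgushev,bdw}. One applies the local formality morphism fibrewise to the jets of $\hbar\pi_\hbar$, twisted by the Grothendieck connection. The result is the Maurer-Cartan element which we denote by $\cK(J(\pi_\hbar))$. It is gauge equivalent to $J(\star)$ for a star product $\star$, which is unique up to equivalence. One says that $\pi_\hbar$ represents the \emph{Kontsevich class} of $\star$. This is a bijection between star products up to equivalence and formal Poisson structures up to formal diffeomorphisms.

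\begin{corollary}\label{cor:poisson}
The map $\star\mapsto J(\star)$ is a bijection from the equivalence classes of star products for $\pi$ to the equivalence classes of quantizations of $\gr\pi$. If $\pi_\hbar$ represents the Kontsevich class of $\star$, then $\cl(J(\star))=[\gr\pi_\hbar]$.
\end{corollary}
\begin{proof}
The gauge transformations just mentioned are generated by fibrewise operators and by $\cO_{TM}$-valued one-forms of order $\hbar$. They act as small isomorphisms, which proves the formula for the class.

It remains to see that $\pi_\hbar\mapsto\gr\pi_\hbar$ is a bijection on equivalence classes. Every formal deformation of $\gr\pi$ is such a graph, and formal diffeomorphisms belong to $\cG_1$ because $\ad X=\mathcal{L}_X$. Let $g=\exp(\hbar^n\ad e)$. Since $\TT M=TM\oplus\gr\pi$, we can write $e_0=X+l_0$ with $l\in\gr\pi_\hbar$. Then $g=g'\exp(\hbar^n\mathcal{L}_X)\exp(\hbar^n\ad l)$ with $g'\in\cG_{n+1}$, and the last factor preserves $\gr\pi_\hbar$. By iteration, $g$ moves $\gr\pi_\hbar$ in the same way as a formal diffeomorphism.
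\end{proof}

\begin{example}[Gauge slices]
Let $f:N\to M$ be transverse to $L$. Suppose that $e^Bf^!L=\gr\pi$ for a two-form $B$ with $f^*H+dB=0$. Pulling back a quantization of $L$, together with its cover, and adding $B$ gives a quantization of $\gr\pi$. So a quantization of $L$ determines a star product on every such slice, up to equivalence.
\end{example}

\begin{example}[Presymplectic forms]
The graph of a closed two-form $\omega$ is presented by the model with $V=0$ and $R=\omega$. The quantum models with this classical limit are the closed forms $\omega+\hbar\omega_1+\cdots$, and small isomorphisms add exact forms of order $\hbar$. The quantizations are therefore classified by $\hbar H^2_{\mathrm{dR}}(M)\hh$, however the rank of $\omega$ varies.
\end{example}

\begin{example}[Further structures]
Theorem~\ref{thm:main} applies to every twisted Poisson structure, and to the $i$-eigenbundle of every generalized complex structure, including those which change type. If $H^2(L)=0$, then $\Def(L)$ is a point by Lemma~\ref{lem:linear}, and the quantization is unique. This is the case for the Cartan-Dirac structure of a compact semisimple group $G$. Its Lie algebroid is that of the conjugation action, so $H^2(L)=H^2(\mathfrak g)\otimes C^\infty(G)^G=0$.
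\end{example}

\section{Application to Phase Space Reduction}
\label{sec:reduction}

A star product cannot be restricted to a constraint surface, but the associated quantization of a Dirac structure can. In this section we use this to compare star products before and after reduction.

\subsection{The Reduction Problem}

Let $(P,\pi)$ be a real Poisson manifold and $\iota:C\to P$ a coisotropic submanifold. We assume that $C$ is transverse to the symplectic leaves. Equivalently, $\pi$ maps the conormal bundle $N^*C$ isomorphically onto a subbundle $F\subset TC$. We also assume that the leaves of $F$ are the fibres of a surjective submersion $p:C\to P'$. Then $P'$ carries the reduced Poisson structure $\pi'$. A vector $\pi(\alpha,\cdot)$ is tangent to $C$ precisely if $\iota^*\alpha=p^*\beta$ for some $\beta$, and in that case it projects to $\pi'(\beta,\cdot)$. Hence
\begin{equation}\label{eq:LC}
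L:=\iota^!\gr\pi=p^!\gr\pi'.
\end{equation}

\begin{definition}
Let $\star$ and $\star'$ be star products for $\pi$ and $\pi'$, and let $E\to C$ be a line bundle. A bimodule structure on $E$ is a unital $(\star,\star')$-bimodule structure on $\Gamma(E)\hh$, given by bidifferential operators along $\iota$ and $p$, such that $f\bullet m\bullet g=(\iota^*f)(p^*g)m+O(\hbar)$. If the trivial line bundle has a bimodule structure, we call $\star'$ a reduction of $\star$.
\end{definition}

This is the notion of quantum reduction studied in \cite{bordemann}. For Marsden-Weinstein quotients, the BRST construction of \cite{bhw}, in the form given in \cite[Sect.~3]{gutt.waldmann}, produces reductions in this sense.

\subsection{A Normal Form Along the Constraint Surface}

Let $\zeta_a$ be a local frame of $F$ and $z^a$ the dual frame. They generate a bundle $\Weyl_F$ of Moyal algebras with $\{\zeta_a,z^b\}=\delta_a^b$. It acts on the bundle with fibres $\CC[[z,\hbar]]$, with $\zeta_a$ acting as $\hbar\,\partial/\partial z^a$. Choose a metric connection $\nabla^F$ on $F$. The curvature of the induced connection on $\CC[[z,\hbar]]$ is the action of $\hbar^{-1}R_F$, where $R_F=R^a_b\,z^b\star\zeta_a$ for a matrix of two-forms $R^a_b$. This matrix is traceless, so $R_F=R^a_b\,z^b\zeta_a$ is quadratic.

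For a model $\cW^\flat=(\star^\flat,D^\flat,R^\flat)$ on $C$ we form the model $\cW^\flat\otimes\Weyl_F$, with connection $D^\flat+\nabla^F$ and curvature form $R^\flat+R_F$. We use the same notation for Poisson models. The bundle of symplectic frames of $F\oplus F^*$ is a cover of $C$. Over it we have $\nabla^F=d+\{\gamma,\cdot\}$ with $\gamma$ quadratic, and $R_F=d\gamma+\frac12\{\gamma,\gamma\}$, since both sides are quadratic and induce the same derivation. So on this cover the model is a shift of an iterated stabilization of $\cW^\flat$. By Propositions~\ref{prop:descent} and~\ref{prop:class},
\begin{equation}\label{eq:weylclass}
\cl(\cW^\flat\otimes\Weyl_F)=\cl(\cW^\flat).
\end{equation}

Put $\cO=\iota^*J_P$ and $\cO'=p^*J_{P'}$, with Grothendieck connections $D$ and $D'$. Let $I\subset\cO$ be the ideal of jets vanishing on $C$. It is preserved by $D$ and satisfies $\{I,I\}\subset I$. We have $\cO/I=J_C$, and $\cO'$ is the subalgebra of $J_C$ annihilated by $\{I,\cdot\}$. The following is a version of Weinstein's splitting theorem in families.

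\begin{lemma}\label{lem:split}
There is an isomorphism $\cO\cong\cO'[[z,\zeta]]$ of bundles of Poisson algebras under which $I=(\zeta)$, and which induces the given inclusion $\cO'\subset\cO/I$. It identifies $\iota^*J(\pi)$ with the shift of $p^*J(\pi')\otimes\Weyl_F$ by a form $r\in\Omega^1(C,I)$.
\end{lemma}
\begin{proof}
We identify $F$ with $N^*C$ by $\pi$, and lift $F^*$ to $\iota^*T^*P$. After correcting the lift by a map to $N^*C$, its image is isotropic for $\pi$. We take the $\pi$-orthogonal complement of $F\oplus F^*$, and lift all of $\iota^*T^*P$ to $\mm$ in such a way that $N^*C$ goes into $I$. This gives fibre coordinates $(y,z,\zeta)$ with $I=(\zeta)$. Let $u_A$ run through the $z^a$ and $\zeta_a$, and let $\omega_{AB}$ be the canonical values of their brackets. Put $v^A=z^a$ if $u_A=\zeta_a$, and $v^A=-\zeta_a$ if $u_A=z^a$. The lowest order term of $\{u_A,\cdot\}$ is then $\partial/\partial v^A$.

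Suppose that $\{u_A,u_B\}\equiv\omega_{AB}+e_{AB}$ modulo $\mm^{k+1}$, with $e_{AB}$ homogeneous of degree $k\geq1$. By the Jacobi identity, $e_{AB}$ is a closed two-form in the variables $v$. It has the primitive
\[
w_B=\int_0^1t\,v^Ae_{AB}(y,tv)\,dt,
\]
and replacing $u_B$ by $u_B-w_B$ removes the error. If $u_B$ is one of the $\zeta$'s, then $w_B\in I$: in each term either $v^A\in I$, or $u_A\in I$ and hence $e_{AB}\in I$. So the property $I=(\zeta)$ is kept. The construction does not depend on the frames. In the limit $\{u_A,u_B\}=\omega_{AB}$. The derivations $\{u_A,\cdot\}$ then commute, and Taylor's formula gives $\cO=\cO^\flat[[z,\zeta]]$, where $\cO^\flat$ is their joint kernel. The projection to $\cO/I=\cO^\flat[[z]]$ identifies $\cO^\flat$ with $\cO'$ as a Poisson algebra.

The one-form $\Xi=D-D'-\nabla^F$ takes values in Poisson derivations. By the Poincar\'e lemma there is a unique $r$, vanishing at $z=\zeta=0$, with $\{r,u_A\}=\Xi u_A$. As $\Xi$ preserves $I$, we have $\partial r/\partial z^a\in I$, and so $r\in\Omega^1(C,I)$. The derivation $\Xi-\{r,\cdot\}$ kills the $u_A$ and therefore preserves $\cO^\flat$. It also maps $\cO^\flat$ into $I$, because $D$ and $D'$ agree on $\cO'\subset\cO/I$. Hence it vanishes. Finally, the shifted curvature form $R_F+(D'+\nabla^F)r+\frac12\{r,r\}$ takes values in $I$. It is Poisson central since $D^2=0$, so it takes values in $\cO^\flat\cap I=0$.
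\end{proof}

The quantum normal form now comes from the classification. Let $\star$ be a star product for $\pi$ and put $\cW=\iota^*J(\star)$. By Proposition~\ref{prop:class}, \textit{ii.)}, there is a quantum model $\cW^\flat$ with classical limit $p^*J(\pi')$ and
\begin{equation}\label{eq:flatclass}
\cl(\cW^\flat)=\cl(\cW).
\end{equation}
By Lemma~\ref{lem:split} and \eqref{eq:weylclass}, the shift of $\cW^\flat\otimes\Weyl_F$ by $r$ has the same classical limit and the same class as $\cW$. The two are thus related by a small isomorphism. We absorb its shift into $r$ and identify $W=W^\flat\otimes\Weyl_F$. Then
\begin{equation}\label{eq:normalform}
D=D^\flat+\nabla^F+\{r,\cdot\,\},\qquad
R^\flat+R_F+(D^\flat+\nabla^F)r+\tfrac12\{r,r\}=0,
\end{equation}
where now $r\in\Omega^1(C,I+\hbar W)$.

\subsection{Bimodules and Characteristic Classes}

\begin{theorem}\label{thm:reduction}
Let $\star$ and $\star'$ be star products on $P$ and $P'$ whose Kontsevich classes are represented by $\pi_\hbar$ and $\pi'_\hbar$. Let $E\to C$ be a line bundle with a connection $\nabla^E$ of curvature $B=(\nabla^E)^2$. Then $E$ has a bimodule structure if and only if
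\begin{equation}\label{eq:criterion}
[\iota^!\gr\pi_\hbar]=[e^{\hbar B}p^!\gr\pi'_\hbar]\qquad\text{in }\Def(L).
\end{equation}
\end{theorem}
\begin{proof}
Put $\cW'=p^*J(\star')$. By Corollary~\ref{cor:poisson} and \eqref{eq:flatclass}, condition \eqref{eq:criterion} says that $\cW^\flat$ and $\cW'+\hbar B$ have the same class. They have the same classical limit. By Proposition~\ref{prop:class} the condition is therefore equivalent to the existence of a small isomorphism between them. Explicitly, this is an identification of the algebras $W^\flat$ and $W'$ by a fibrewise operator $\id+O(\hbar)$, together with a form $b\in\Omega^1(C,W')$ such that
\begin{equation}\label{eq:small}
D^\flat=D'+[b,\cdot\,],\qquad R^\flat=\hbar\,(B+D'b+b\star'b).
\end{equation}

Assume first that \eqref{eq:small} holds. The bundle $\cN=W'[[z]]\otimes E$ is a left module over $W=W'\otimes\Weyl_F$ and a right module over $W'$. Modulo $\hbar$ it is $J_C\otimes E$ with the obvious actions. In particular $I\cN\subset\hbar\cN$, so that $\hbar^{-1}r$ acts on $\cN$. Define
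\[
\nabla_0=D'+\nabla^F+\nabla^E+b,\qquad\nabla=\nabla_0+\hbar^{-1}r,
\]
with $b$ and $r$ acting from the left. By \eqref{eq:small} the curvature of $\nabla_0$ is $\hbar^{-1}(R^\flat+R_F)$. By \eqref{eq:normalform} the connection $\nabla$ is flat, and it is compatible with $D$ on $W$ and with $D'$ on $W'$.

Modulo $\hbar$ it is compatible with the Grothendieck connection of $J_C$. Hence $\nabla=-\delta_C+\nabla_1$, where $\delta_C$ is the fibrewise de Rham differential in $(y,z)$, and $\nabla_1$ does not lower the degree in $(y,z)$ modulo $\hbar$. Let $h_C$ be the usual homotopy for $\delta_C$. The operator $\id-h_C\nabla_1$ is invertible modulo $\hbar$, hence invertible. As in \cite{fedosov}, the map $m\mapsto(\id-h_C\nabla_1)^{-1}m$ is a bijection from $\Gamma(E)\hh$ to the flat sections of $\cN$, inverse to evaluation at $y=z=0$. Each of its coefficients is a differential operator. The jets of functions on $P$ and $P'$ are flat sections of $W$ and $W'$, so they act on the flat sections of $\cN$. This is a bimodule structure on $E$.

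Conversely, let a bimodule structure be given, and let $\cN$ be the bundle of jets of elements of $\Gamma(E)\hh$. Since the actions are bidifferential, $\cN$ is a bundle of $(W,W')$-bimodules. Its Grothendieck connection $\nabla$ is flat and compatible with $D$ and $D'$. Again $I\cN\subset\hbar\cN$. So $z^a$ and $\partial_a=\hbar^{-1}\zeta_a$ act on $\cN$, and they satisfy the canonical commutation relations.

Modulo $\hbar$ the operator $z^a$ is a multiplication by an element of $\mm$, and its higher terms are differential operators. Hence for each $k$ there is, locally on $C$, a constant $c_k$ such that $z^\alpha\cN$ vanishes to order $|\alpha|-c_k$ modulo $\hbar^k$, for all multi-indices $\alpha$. Consequently the series
\[
\Pi=\sum_\alpha\frac{(-1)^{|\alpha|}}{\alpha!}z^\alpha\partial^\alpha
\]
converges. It is a projection onto the joint kernel $\cN^\flat$ of the $\partial_a$, and its kernel is $\sum_az^a\cN$. The bundle $\cN^\flat$ is a $(W^\flat,W')$-bimodule. Modulo $\hbar$ it is free of rank one over $J_C/(z)=\cO'$, and the two actions coincide.

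Choose a bundle map $E\to\cN$ which splits the evaluation of jets, and let $\varepsilon:E\to\cN^\flat$ be its composition with $\Pi$. Acting on $\varepsilon$ from the left and from the right gives bijections $W^\flat\otimes E\to\cN^\flat$ and $W'\otimes E\to\cN^\flat$. So the rule $a\bullet\varepsilon=\varepsilon\bullet S(a)$ defines an algebra isomorphism $S=\id+O(\hbar)$ from $W^\flat$ to $W'$. It is a fibrewise operator. Indeed, after setting $z=0$ in the jets, both bijections become series of differential operators with the same invertible leading term of order zero. We use $S$ and $\varepsilon$ to identify $W^\flat=W'$ and $\cN^\flat=W'\otimes E$.

By \eqref{eq:normalform}, the connection $\nabla_0=\nabla-\hbar^{-1}r$ is compatible with $D^\flat+\nabla^F$ and has curvature $\hbar^{-1}(R^\flat+R_F)$. Since $\nabla^F\zeta_a$ is a combination of the $\zeta$'s, it preserves $\cN^\flat$, where $R_F$ acts by zero. It is also compatible with $D'$ for the right action. Hence on $\cN^\flat$ we have $\nabla_0=D'+\nabla^E+b$ for some $b\in\Omega^1(C,W')$ acting from the left. Its compatibility with $D^\flat$ and the formula for its curvature are the two equations \eqref{eq:small}.
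\end{proof}

Call a formal Poisson structure $\pi_\hbar$ deforming $\pi$ \emph{reducible} if it maps $N^*C$ into $F\hh$. Classical reduction then gives a formal Poisson structure $\pi_\hbar^{\mathrm{red}}$ on $P'$.

\begin{corollary}[Quantization commutes with reduction]\label{cor:QR}
Assume that the fibres of $p$ have vanishing first cohomology, and let $\star$ be a star product for $\pi$.
\begin{enumerate}
\item Any two reductions of $\star$ are equivalent.
\item If the Kontsevich class of $\star$ is represented by a reducible $\pi_\hbar$, then $\star$ has a reduction, and the Kontsevich class of the reduction is represented by $\pi_\hbar^{\mathrm{red}}$.
\item If the second cohomology of the fibres vanishes as well, then every $\star$ has a reduction.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:reduction}, $\star'$ is a reduction of $\star$ if and only if $p^!\cl(J(\star'))=\iota^!\cl(J(\star))$. By Proposition~\ref{prop:descent} the map $p^!$ is injective, and it is bijective in case \textit{iii.)}. For reducible $\pi_\hbar$, the computation leading to \eqref{eq:LC} gives $\iota^!\gr\pi_\hbar=p^!\gr\pi_\hbar^{\mathrm{red}}$. All claims now follow from Corollary~\ref{cor:poisson}.
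\end{proof}

\begin{remark}
All assumptions hold for the zero level of a momentum map on which a connected compact semisimple group acts freely. The corollary then determines the Kontsevich class of the BRST reduced star product. For a torus, \eqref{eq:criterion} is still necessary and sufficient for a bimodule, but it need not determine $\star'$. Already in the symplectic case the reduced class then depends on the quantum momentum map \cite{reichert}.
\end{remark}

\appendix

\section{The formality morphism in families}
\label{sec:formality}

\subsection{Kontsevich's theorem}

We write $\partial_{\mathrm H}$ for the Hochschild differential.

\begin{theorem}[Kontsevich {\cite[Sects.~4, 6, 7]{kontsevich}}]\label{thm:kontsevich}
There is an $L_\infty$-morphism $(\cU_n)_{n\geq1}$ from polyvector fields to polydifferential operators on the formal disc of dimension $k$, with the following properties.
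\begin{enumerate}
\item $\cU_1$ is the Hochschild-Kostant-Rosenberg map, which identifies polyvector fields with the cohomology of $\partial_{\mathrm H}$.
\item All $\cU_n$ are $\mathrm{GL}_k$-equivariant.
\item For $n\geq2$, $\cU_n$ vanishes if one of its arguments is a linear vector field.
\end{enumerate}
\end{theorem}

We also need the form of the construction. The map $\cU_n$ is a sum over directed graphs without double edges. The $n$ aerial vertices carry the polyvector fields, the ground vertices carry the arguments of the operator, and each edge differentiates its target. The weight of a graph is the integral of a product of one-forms, one for each edge, over a configuration space of the upper half plane. If $n\geq2$, a graph with an isolated aerial vertex has weight zero, because the integrand is pulled back from a space of lower dimension. Hence $\cU_n$ also vanishes for $n\geq2$ if one argument is a constant function. We normalize $\cU_1(\pi)(f,g)=\frac12\{f,g\}$.

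\subsection{Quantization of formal Poisson models}

The following construction is that of \cite{kontsevich.varieties,severa.families,severa.dirac}, with different powers of $\hbar$. Let $\sigma=(\pi,d+A,R)$ be a formal triple in a local trivialization. We extend the $\cU_n$ multilinearly over $\Omega^\bullet(Q)$ and put
\[
\sigma^\hbar=\hbar\pi+A+\hbar^{-1}R,\qquad
\tau=\sum_{n\geq1}\frac1{n!}\,\cU_n(\sigma^\hbar,\ldots,\sigma^\hbar)=\tau^0+\tau^1+\tau^2.
\]
Here $\tau^j$ is a $j$-form on $Q$ with values in operators of $2-j$ arguments. The sum converges, since the form degree bounds the number of entries $A$ and $R$. We define $\cK(\sigma)=(\star_\pi,\hat D,\hat R)$ by
\[
f\star_\pi g=fg+\tau^0(f,g),\qquad\hat D=d+\tau^1,\qquad\hat R=\hbar\tau^2.
\]
Thus $\star_\pi$ is Kontsevich's unital product for $\hbar\pi$, and $\tau^1=A+O(\hbar)$, $\hat R=R+O(\hbar)$. By properties \textit{ii.)} and \textit{iii.)} of Theorem~\ref{thm:kontsevich}, the result does not depend on the trivialization.

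Rescaling $j$-vector fields by $\hbar^{j-1}$ preserves the Schouten bracket. Therefore
\[
\Phi^\hbar:=d\sigma^\hbar+\tfrac12[\sigma^\hbar,\sigma^\hbar]-\hbar^{-1}H=\sum_j\hbar^{2-j}\Phi^j(\sigma).
\]
On the other side put $\hat\Phi=d\tau+\partial_{\mathrm H}\tau+\frac12[\tau,\tau]-\hbar^{-1}H$. With signs chosen to match \eqref{eq:Phi}, its components $\hat\Phi^0,\ldots,\hat\Phi^3$ are the associator of $\star_\pi$, the failure of $\hat D$ to be a derivation, $\hat D^2-\{\hat R,\cdot\}$, and $\hbar^{-1}(\hat D\hat R-H)$; compare \cite[Sect.~4]{severa.dirac}. Since $H$ is constant on the fibres, the $L_\infty$-relations give
\begin{equation}\label{eq:Linfty}
\hat\Phi=\sum_{n\geq0}\frac1{n!}\,\cU_{n+1}(\Phi^\hbar,\sigma^\hbar,\ldots,\sigma^\hbar).
\end{equation}

\begin{proposition}\label{prop:K}
If $\sigma$ is a formal Poisson model, then $\cK(\sigma)$ is a quantum model with the same classical limit. The map $\cK$ commutes with pull-backs, with adding scalar two-forms to $R$, and with stabilization.
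\end{proposition}
\begin{proof}
The first claim follows from \eqref{eq:Linfty}. Compatibility with pull-backs is clear. A scalar two-form is constant on the fibres, so it contributes through $\cU_1$ only.

Stabilization adds the constant bivector $\partial_\zeta\wedge\partial_z$ to $\pi$. In a non-zero term, a vertex carrying this bivector has no incoming edges. Its two outgoing edges end at two different ground vertices, because no coefficient of $\sigma$ depends on $z$ or $\zeta$. So such vertices occur in $\tau^0$ only. There we can fix the two ground vertices at $0$ and $1$, and the weight factorizes into one integral for each such vertex and one for the rest of the graph. Summing over the number of such vertices gives the tensor product of $\star_\pi$ with the Moyal product.
\end{proof}

\subsection{Dequantization}

\begin{proposition}\label{prop:deq}
To every quantum model $\cW$ one can assign a formal Poisson model $\sigma(\cW)$ and a fibrewise operator $S=\id+O(\hbar)$ which transports $\cW$ to $\cK(\sigma(\cW))$. The assignment commutes with pull-backs and with vector bundle isomorphisms, and $\sigma(\cK(\sigma))=\sigma$.
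\end{proposition}
\begin{proof}
For a formal triple put $\cU^\pi=\sum_n\frac1{n!}\cU_{n+1}(\,\cdot\,,\hbar\pi,\ldots,\hbar\pi)$. This map is $\cU_1+O(\hbar)$, so it is injective, and it is bijective on functions. If $\Phi^i=0$ for all $i<j$, then \eqref{eq:Linfty} gives
\begin{equation}\label{eq:triangular}
\hat\Phi^j=\cU^\pi(\hbar^{2-j}\Phi^j).
\end{equation}
Suppose in addition that $\hat\Phi^j=\pm\hbar^n\partial_{\mathrm H}c+O(\hbar^{n+1})$. Then \eqref{eq:triangular} shows that $\partial_{\mathrm H}c$ lies in the image of $\cU_1$. A coboundary in this image is zero, so $c$ is a cocycle. We use this observation twice. Write $\cW=(\star,D,R)$.

First we treat the product. Suppose that, after a transport, we have found $\pi=\sum_{i<n-1}\hbar^i\pi_i$ with $\star=\star_\pi+\hbar^nc+O(\hbar^{n+1})$. We start with $n=1$ and $\pi=0$. Since $\star$ is associative, the observation with $j=0$ shows that $c$ is a cocycle. Hence $c=\cU_1(\pi_{n-1})+\partial_{\mathrm H}T$, for a unique bivector field $\pi_{n-1}$ and a unique differential operator $T$ without first order part. As both products are unital, $T1=0$. We add $\hbar^{n-1}\pi_{n-1}$ to $\pi$ and transport by $\id\pm\hbar^nT$, with the sign which removes the coboundary. In the limit we obtain $S$ and $\pi$ such that $\star=\star_\pi$ after transport by $S$. By \eqref{eq:triangular} we have $\Phi^0=0$. This construction is pointwise on $Q$ and $\mathrm{GL}$-equivariant. If the product was of the form $\star_\pi$ from the start, it returns $\pi$ and $S=\id$.

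Next we treat the transported connection, in a local trivialization. Suppose that we have found $A$ with $D=d+\cU^\pi(A)+\hbar^nc+O(\hbar^{n+1})$, starting with $n=0$ and $A=0$. Since $D$ acts by derivations of $\star_\pi$, the observation with $j=1$ shows that $c$ takes values in vector fields. We add $\hbar^nc$ to $A$. In the limit $D=d+\cU^\pi(A)=d+\tau^1$. The form $A$ with this property is unique, so the local connections $d+A$ fit together.

Finally, $\hbar\tau^2$ is $\cU^\pi$ applied to the two-form of the triple, plus a term which depends on $\pi$ and $A$ only. So exactly one two-form produces the transported $R$. We have found a formal triple $\sigma(\cW)$ whose image under $\cK$ is the transport of $\cW$. Thus $\hat\Phi=0$, and \eqref{eq:triangular} gives $\Phi^j=0$ successively for all $j$. The triple has the classical limit of $\cW$, so it is a formal Poisson model. The remaining claims follow from the properties of the first step and the uniqueness in the other two.
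\end{proof}

\end{document}
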